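\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HN}{H_\theta^{1/2,N}}
\newcommand{\av}[1]{\|#1\|_\theta}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lam}{\Lambda}

\begin{document}

\title[Scattering of quadratic fully nonlinear NLS]{Small data scattering of quadratic fully nonlinear Schr\"odinger equations in 3 and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for small solutions of
$$
iu_t+M\Delta u=F(u,\nabla u,\nabla^2u)\quad\text{in }\R^{1+d},\ d\ge3.
$$
Here $F$ is any smooth nonlinearity that vanishes to second order and has a symmetric principal part. If $d=3$, we also require that each quadratic term contain a derivative. No null, gauge or non-resonance condition is imposed. The data belong to an unweighted Sobolev space with angular regularity. The proof combines the spatial decay of angularly regular functions with angularly averaged Strichartz estimates to build a local smoothing weight from the solution itself. We also show that scattering fails in two dimensions.
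\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the fully nonlinear Schr\"odinger system
\begin{equation}\label{eq}
\begin{cases}
iu_t+M\Delta u=F(u,\nabla u,\nabla^2u)\quad\text{in }\R^{1+d},\\
u(0,x)=\varphi(x).
\end{cases}
\end{equation}
The unknown takes values in $\mathbb C^m$, $M$ is a diagonal matrix with positive entries, and $F$ is smooth, in the real sense, near the origin. The class \eqref{eq} contains the general quasilinear equation
\begin{equation}\label{qnls}
iu_t+g^{jk}(u,\nabla u)\partial_j\partial_ku=F_0(u,\nabla u),\qquad g^{jk}\text{ real},\quad g^{jk}(0)=\delta^{jk}.
\end{equation}
It also contains derivative systems such as the three-wave model of laser--plasma interaction in \cite{CC}. In a semilinear system, negative entries of $M$ are removed by conjugating the corresponding components.

Write $\mathbf u=(u,\nabla u,\nabla^2u)$, and let $\mathbf z=(z,z_j,z_{jk})$, $z_{jk}=z_{kj}$, be the argument of $F$. The derivative of $F$ in the second order variables has the form $(\zeta_{jk})\mapsto h^{jk}(\mathbf z)\zeta_{jk}$, where $h^{jk}=h^{kj}$ are real-linear maps of $\mathbb C^m=\R^{2m}$. Our assumptions are:
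\begin{itemize}
\item[(F1)] $F(\mathbf z)=O(|\mathbf z|^2)$;
\item[(F2)] every $h^{jk}(\mathbf z)$ is a symmetric map of $\R^{2m}$;
\item[(F3)] if $d=3$, then $F(z,0,0)=O(|z|^3)$.
\end{itemize}
For $m=1$ we have $h^{jk}\zeta=a^{jk}\zeta+b^{jk}\bar\zeta$, and (F2) says only that $a^{jk}$ is real. This keeps heat terms of uncontrolled sign out of the linearized equation. Nothing is assumed about the first order terms. With $S(t)=e^{itM\Delta}$, the integral form of \eqref{eq} is
$$
u(t)=S(t)\varphi-i\int_0^tS(t-t')F(\mathbf u(t'))\,dt'.
$$

Whether small solutions of such equations are global is a classical question. For quadratic nonlinearities compatible with the energy method, Shatah \cite{Sh} and Klainerman and Ponce \cite{KP} answered it for localized data when $d\ge5$. The closest earlier result in lower dimensions is due to Hayashi, Miao and Naumkin \cite{HMN}. It concerns scalar semilinear equations, $F=F(u,\nabla u)$, with data in weighted Sobolev spaces, and for $d=3,4$ it requires a derivative in each quadratic term. Further semilinear quadratic equations with localized data are treated in \cite{HN,GMS,Wa} for $d=3$, and recently in \cite{Liu} for $d=2$. For general quasilinear equations there is a local theory \cite{KPV2,MMT}. Ifrim and Tataru \cite{IT} obtained a global theory for unweighted data when the interactions are cubic. With quadratic interactions in three dimensions, global results are known for special systems, for instance the Euler--Korteweg system \cite{AH}. To our knowledge the problem for \eqref{eq}, and already for \eqref{qnls}, has remained open in dimensions $3$ and $4$, even for $C_0^\infty$ data.

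A quadratic term such as $u\,\partial_1u$ loses a derivative. By Mizohata's condition \cite{Mi}, one can expect to recover it only if the coefficient $u$ is integrable along lines, and no $H^s$ norm controls such integrals. This is why the local theory of \cite{KPV2,MMT} needs weights or $\ell^1$ summability over cubes. The local smoothing estimate recovers the derivative, but it places a growing weight on the nonlinearity. We handle this weight with the idea that Cho and Lee \cite{CL} used for a semilinear equation with growing coefficients in two dimensions. Angular regularity gives spatial decay, and angularly averaged Strichartz estimates \cite{GLNW,G1,GHN} supply exponents beyond the usual range.

Let $\Omega$ denote the rotation fields $x_j\partial_k-x_k\partial_j$, and let $Z=(\nabla,\Omega)$. Throughout, $N\ge3d+7$ is a fixed integer, and
$$
\|f\|_{\HN}=\sum_{|\alpha|\le N}\|Z^\alpha f\|_{H^{1/2}}.
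$$
The space $\HN$ contains the Schwartz class and all radial functions in $H^{N+1/2}$, so its elements need have no finite moments. They do satisfy
\begin{equation}\label{decay0}
|f(x)|\lesssim\langle x\rangle^{-\frac{d-1}2}\|f\|_{\HN}.
\end{equation}
By a solution on an interval $I$ we mean a function $u\in C(I;\HN)$ that satisfies \eqref{eq} in the sense of distributions. We begin with a local statement.

\begin{prop}\label{prop:uniq}
Let $d\ge3$ and assume {\rm(F1)} and {\rm(F2)}. There is $\ve_1>0$ with the following property. If two solutions on $I$ agree at one time, and one of them has norm at most $\ve_1$ in $L^\infty(I;\HN)$, then they agree on $I$.
\end{prop}

The main result is the following.

\begin{thm}\label{thm:main}
Let $d\ge3$ and assume {\rm(F1)--(F3)}. If $\ve=\|\varphi\|_{\HN}$ is sufficiently small, then \eqref{eq} has a unique solution $u\in C(\R;\HN)$, and $\sup_t\|u(t)\|_{\HN}\lesssim\ve$. Moreover, there are $\varphi_\pm\in\HN$ such that
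\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-S(t)\varphi_\pm\|_{\HN}=0,\qquad \|\varphi_\pm-\varphi\|_{L^2}\lesssim\ve^2.
\end{equation}
\end{thm}

Compared with \cite{HMN}, Theorem \ref{thm:main} allows second derivatives in $F$, covers systems with arbitrary masses, removes the weights from the data, and drops the derivative condition when $d=4$.

Let us describe the main steps. To control a term $u\,\nabla Z^\alpha u$ by local smoothing, we need a radial weight $W$ with
$$
|u(t,x)|\lesssim\ve W(|x|)\ \text{ for all }t,\qquad \int_0^\infty W\,dr\lesssim1,\qquad W\lesssim\langle r\rangle^{-1}.
$$
For $d\ge4$ this follows from \eqref{decay0}. For $d=3$ the integral of the bound \eqref{decay0} diverges. It would be enough to have $\sup_{t,\theta}|u|\in L^q(\R^3)$ for some $q<3$, and we deduce this from a space-time $L^q$ estimate. The usual Strichartz estimates give only $q\ge\frac{10}3$, but the angularly averaged ones give every $q>\frac{14}5$. The resulting weight depends on the solution and need not be monotone. We prove a variable coefficient smoothing estimate that is uniform over all such weights, and it controls the high frequencies. For the low frequencies we use a trilinear estimate that requires $q<\frac{20}7$, which is again inside the averaged range.

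Several ingredients have precedents. The pairing of smoothing and maximal function estimates is from Kenig, Ponce and Vega \cite{KPV1}. Guo \cite{G2} used a spherically averaged maximal function for a cubic semilinear derivative equation in two dimensions. Commuting only with translations and rotations, and combining the resulting decay with local energy estimates, is the method of Keel, Smith and Sogge \cite{KSS} for wave equations. Smoothing with general radial weights for the free flow is due to Barcel\'o, Ruiz and Vega \cite{BRV}. Positive commutator arguments for variable coefficients go back to Doi \cite{Doi}, and Shao and Zhou \cite{SZ} combine momentum and energy identities in the quasilinear local theory.

The restriction on the dimension cannot be removed.

\begin{thm}\label{thm:non}
Let $d=2$, $m=1$, $M=1$ and $F=|\nabla u|^2$. If $u\in C([0,\infty);H^1)$ satisfies \eqref{eq} and $\|u(t)-e^{it\Delta}\varphi_+\|_{H^1}\to0$ as $t\to\infty$, then $\varphi_+=0$. In particular, \eqref{scat} fails for small nonzero multiples of any nonzero $C_0^\infty$ function.
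\end{thm}

Nor can (F3) be dropped, since for $F=|u|^2$ in $\R^3$ there are arbitrarily small smooth radial data without a global solution (\cite{II}; see Remark \ref{rem:3d}). Our theorem does not cover the terms $u^2$ and $\bar u^2$ in $\R^3$, which are harmless for localized data in the semilinear case \cite{HN,GMS}. We have not tried to minimize $N$.

Section 2 collects the Sobolev, Strichartz and weighted estimates. Section 3 contains the smoothing estimate and the proof of Proposition \ref{prop:uniq}. Theorem \ref{thm:main} is proved in Section 4, and Theorem \ref{thm:non} in Section 5.

\medskip
\noindent\textbf{Notations.}

\noindent$\bullet$ Multipliers: $\Lam=(1-\Delta)^{1/2}$ and $J_\lambda=\chi(D/\lambda)$. Here $0\le\chi\le1$ is smooth and radial, with $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. For dyadic $\lambda$ we put $P_\lambda=J_\lambda-J_{\lambda/2}$. If $d=3$ we use all $\lambda\in2^{\mathbb Z}$. If $d\ge4$ we use only $\lambda\ge1$ and redefine $P_1=J_1$. The class $S^k$ consists of the symbols with $|\partial^\gamma a(\xi)|\le C_\gamma\langle\xi\rangle^{k-|\gamma|}$.

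\noindent$\bullet$ Vector fields: $|f|_k=\sum_{|\alpha|\le k}|Z^\alpha f|$. The fields $Z$ commute with radial multipliers. Also, $Z^\alpha\partial^\gamma-\partial^\gamma Z^\alpha$ is a linear combination of terms $\partial^{\gamma'}Z^\beta$ with $|\gamma'|=|\gamma|$ and $|\beta|<|\alpha|$.

\noindent$\bullet$ Mixed norms: $\av f$ is the $L^2$ norm of $f$ on the sphere of radius $|x|$, with normalized measure. We regard it as a radial function on $\R^d$. The norm of $L^p_{t,\rho}L^2_\theta$ is the $L^p(dt\,dx)$ norm of $\av f$, and similarly for $L^2_tL^p_\rho L^2_\theta$.

\noindent$\bullet$ Exponents: $(q,\tilde q)=(\frac{17}6,\frac{17}5)$ if $d=3$, and $(q,\tilde q)=(3,3)$ if $d\ge4$. Thus $\frac2q+\frac1{\tilde q}=1$. We also put $\sigma=\lfloor\frac{d+1}2\rfloor$ and $N_0=\lfloor\frac N2\rfloor+2$, so that
\begin{equation}\label{count}
N_0+\sigma+d+1\le N.
\end{equation}

\noindent$\bullet$ The inner product is $(f,g)=\operatorname{Re}\int f\cdot\bar g\,dx$. Repeated indices are summed. Implicit constants may depend on $d,m,N,M,F$, but never on a time interval, a weight or a mollification parameter.

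\section{Preliminary lemmas}

We start with the angularly averaged Strichartz estimate.

\begin{lem}[Guo \cite{G1}; see also \cite{GHN}]\label{lem:guo}
Let $d=3$ and $\frac{10}3<p_0<\infty$. Then
$$
\|e^{it\Delta}P_1f\|_{L^2_tL^{p_0}_\rho L^2_\theta}\lesssim\|f\|_{L^2}.
$$
\end{lem}

\begin{cor}\label{cor:str}
Let $d\ge3$ and $p\in\{q,\tilde q\}$. Then
\begin{equation}\label{str}
\|S(t)P_\lambda f\|_{L^p_{t,\rho}L^2_\theta}\lesssim\lambda^{\frac d2-\frac{d+2}p}\|f\|_{L^2}.
\end{equation}
If $d=3$, we also have
\begin{equation}\label{max}
\big\|\sup_t\av{S(t)f}\big\|_{L^q(\R^3)}\lesssim\|f\|_{H^1}.
\end{equation}
\end{cor}

\begin{proof}
We may argue componentwise and rescale time, so let $M=1$. For $d\ge4$, \eqref{str} follows from the usual Strichartz estimate in $L^3_tL_x^{6d/(3d-4)}$, Bernstein's inequality and H\"older's inequality on the sphere.

Let $d=3$. H\"older's inequality between Lemma \ref{lem:guo} and conservation of the $L^2$ norm gives \eqref{str} for $\lambda=1$ and $p=4-4/p_0$. Take $p_0=\frac{24}7$ and $p_0=\frac{20}3$, and then rescale.

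For $w=S(t)P_\lambda f$ we have $\sup_t\av w^q\le q\int\av w^{q-1}\av{w_t}\,dt$ and $w_t=i\Delta w$. Hence \eqref{str} gives $\|\sup_t\av w\|_{L^q}\lesssim\lambda^{\frac32-\frac3q}\|f\|_{L^2}$. Since $0<\frac32-\frac3q<1$, summing in $\lambda$ gives \eqref{max}.
\end{proof}

The next lemma is Strauss' inequality \cite{St} in angular form. It implies \eqref{decay0}.

\begin{lem}\label{lem:sob}
We have
$$
|f(x)|\lesssim\sum_{|\beta|\le\sigma}\av{\Omega^\beta f},\qquad \av f\lesssim\langle x\rangle^{-\frac{d-1}2}\|f\|_{H^d}.
$$
\end{lem}

\begin{proof}
The first bound is Sobolev's inequality on the sphere, because $\sigma>\frac{d-1}2$. For the second, use $H^d\subset L^\infty$ when $r=|x|\le1$. When $r\ge1$, use
$$
r^{d-1}\av f^2(r)\le2\int_r^\infty\av f\av{\nabla f}\,\rho^{d-1}d\rho.\qedhere
$$
\end{proof}

For a right-continuous function $w:[0,T)\to L^2$, $T\le\infty$, let
$$
\|w\|_V=\sup_t\|w(t)\|_{L^2}+\sup_{t_0<\dots<t_n}\Big(\sum_{j=1}^n\|S(-t_j)w(t_j)-S(-t_{j-1})w(t_{j-1})\|_{L^2}^2\Big)^{1/2}.
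$$
Bounded scalar Fourier multipliers are bounded on $V$. A \emph{$p$-atom} is a finite sum $\psi=\sum_j1_{[t_{j-1},t_j)}S(t)\psi_j$ with $\sum_j\|\psi_j\|_{L^2}^p\le1$. Every $2$-atom satisfies $\|\psi\|_V\lesssim1$. By duality in $\ell^2(L^2)$,
\begin{equation}\label{dual}
\Big\|\int_0^tS(t-t')G(t')\,dt'\Big\|_V\lesssim\sup_{\psi\text{ a 2-atom}}\Big|\int_0^T(G,\psi)\,dt\Big|.
\end{equation}
We also use the embedding $V^2\subset U^p$ for $2<p<\infty$ \cite[Corollary 2.6]{HHK}. It says that every $w\in V$ is a sum $\sum_na_n\psi^{(n)}$ of $p$-atoms with $\sum_n|a_n|\lesssim\|w\|_V$.

\begin{lem}\label{lem:V}
Let $p\in\{q,\tilde q\}$ and $s\in\R$. Then
\begin{gather}
\|\partial^\gamma P_\lambda w\|_{L^p_{t,\rho}L^2_\theta}\lesssim\lambda^{|\gamma|+\frac d2-\frac{d+2}p}\langle\lambda\rangle^{-s}\|\Lam^sw\|_V,\label{V1}\\
\|w\|_{L^{\tilde q}_{t,\rho}L^2_\theta}+\|w\|_{L^\infty_{t,x}}+\|\nabla w\|_{L^q_{t,\rho}L^2_\theta}\lesssim\|\Lam^dw\|_V.\label{V2}
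\end{gather}
Moreover, the numbers $b_k=\sup\{\av{w(t)}:0\le t<T,\ k\le|x|\le k+1\}$ satisfy
\begin{equation}\label{V3}
\sum_{k\ge0}b_k+\sup_{k\ge0}(k+1)b_k\lesssim\|\Lam^dw\|_V.
\end{equation}
\end{lem}

\begin{proof}
Raising to the power $p$ and adding over the time intervals, we extend \eqref{str} from free solutions to $p$-atoms, and hence to $V$. This gives \eqref{V1}. Summation in $\lambda$ and Sobolev's inequality give \eqref{V2}. For $d=3$ the low frequency sums converge because $\frac32-\frac5{\tilde q}=\frac1{34}$ and $\frac32-\frac5q=-\frac9{34}>-1$.

Lemma \ref{lem:sob} gives $b_k\lesssim(k+1)^{-(d-1)/2}\|\Lam^dw\|_V$. This proves \eqref{V3}, except for the sum when $d=3$. In that case \eqref{max} extends to $q$-atoms, because $\sup_t\av\psi^q\le\sum_j\sup_t\av{S(t)\psi_j}^q$. Therefore
$$
w^*:=\sup_t\av w+\sup_t\av{\nabla w}\quad\text{satisfies}\quad\|w^*\|_{L^q(\R^3)}\lesssim\|\Lam^2w\|_V.
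$$
For $k\ge1$ we have $b_k\le\int_k^{k+1}w^*dr$. Thus
$$
\sum_{k\ge1}b_k\le\int_1^\infty w^*dr\lesssim\|w^*\|_{L^q(\R^3)}\Big(\int_1^\infty r^{-\frac2{q-1}}dr\Big)^{1-\frac1q}.
$$
The last integral converges because $q<3$.
\end{proof}

By a \emph{weight} we mean a function of $r=|x|$ of the form
$$
W(r)=\sum_{k\in\mathbb Z}c_{|k|}\langle r-k\rangle^{-2},\qquad c_0=1,\quad 0\le c_k\le\frac1k\ \ (k\ge1),\quad \sum_{k\ge1}c_k\le1.
$$
It is smooth and even in $r$. With constants independent of $W$,
\begin{equation}\label{W}
\begin{gathered}
\langle r\rangle^{-2}\le W\lesssim\langle r\rangle^{-1},\qquad\int_0^\infty W\,dr\lesssim1,\\
|W^{(j)}|\lesssim_jW,\qquad W(x)\lesssim\langle x-y\rangle^2W(y).
\end{gathered}
\end{equation}
For the upper bound, split the sum at $k=r/2$. The other properties hold term by term. We write $L^2_\pm=L^2(\R^d,W^{\pm1}dx)$, with norms $\|\cdot\|_\pm$.

\begin{cor}\label{cor:W}
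Let $\mathcal W$ be a finite family with $\sum_{w\in\mathcal W}\|\Lam^dw\|_V\le\delta$. Then there is a weight $W$ such that $\sum_{w\in\mathcal W}\av w\lesssim\delta W$ on $[0,T)\times\R^d$.
\end{cor}

\begin{proof}
For $k\ge1$ take $c_k=(C\delta)^{-1}\sum_wb_k(w)$, where $C$ is the constant in \eqref{V3}.
\end{proof}

The last lemma concerns multipliers on the weighted spaces.

\begin{lem}\label{lem:mult}
Let $W$ be a weight.
\begin{enumerate}
\item If $a\in S^0$, then $a(D)$ is bounded on $L^2_+$ and on $L^2_-$.
\item If $a\in S^1$, $\tau\in\{0,1\}$ and $|b|+|\nabla b|\le W^\tau$, then
$$
\|W^{\frac12-\tau}[a(D),b]f\|_{L^2}\lesssim\|f\|_+.
$$
\end{enumerate}
The bounds depend only on finitely many seminorms of $a$.
\end{lem}

\begin{proof}
Let $Q_\ell$, $\ell\in\mathbb Z^d$, be the unit cubes. Consider the blocks $1_{Q_\ell}\mathcal T1_{Q_{\ell'}}$ of $\mathcal T=a(D)$ and of $\mathcal T=[a(D),b]$. For every $L$ their norms on $L^2$ are, respectively,
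$$
O(\langle\ell-\ell'\rangle^{-L})\quad\text{and}\quad O(\langle\ell-\ell'\rangle^{-L}W(\ell)^\tau).
$$
For distant cubes this follows from \eqref{W} and the rapid decay of the kernel of $a(D)$. For nearby cubes it follows from Plancherel's theorem and from Calder\'on's commutator estimate
$$
\|[a(D),b]\|_{L^2\to L^2}\lesssim\|b\|_{W^{1,\infty}},\qquad a\in S^1
$$
(see \cite[Chapter VII]{Stein}), applied to $b$ times a cutoff equal to $1$ on both cubes. Schur's test and the last property in \eqref{W} finish the proof.
\end{proof}

In particular, the operators $J_\lambda$, $\lambda\ge1$, are uniformly bounded on $L^2_\pm$ and converge strongly to the identity. If $\widehat f$ is supported in $|\xi|\ge K\ge1$, then $f=K^{-1}a_j(D/K)\partial_jf$ with $a_j(\xi)=-i\xi_j|\xi|^{-2}(1-\chi(2\xi))$. Hence
\begin{equation}\label{poin}
\|f\|_+\le CK^{-1}\|\nabla f\|_+.
\end{equation}

\section{Local smoothing and uniqueness}

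\subsection{The linear estimate}
Let $J$ be either the identity or $J_\kappa$ with $\kappa\ge1$. Let $h^{jk}(t,x)=h^{kj}(t,x)$ be symmetric maps of $\R^{2m}$. We consider
\begin{equation}\label{lin}
iv_t+M\Delta v=J\partial_j(h^{jk}\partial_kJv)+G\quad\text{on }[0,T].
\end{equation}

\begin{lem}\label{lem:lin}
There are constants $\delta_0>0$ and $K\ge1$ with the following property. Let $W$ be a weight, and suppose that
\begin{equation}\label{hyp}
|h|+|\nabla h|+|\nabla^2h|+|h_t|\le\delta_0W.
\end{equation}
If $v:[0,T]\to H^2$ is Lipschitz and solves \eqref{lin}, then
\begin{equation}\label{smooth}
\|v\|_{L^\infty_tH^{1/2}}+\|\nabla v\|_{L^2_tL^2_+}\lesssim\|v(0)\|_{H^{1/2}}+\|G\|_{L^2_tL^2_-}+\|v\|_{L^2_tL^2_+}.
\end{equation}
If $\widehat v$ is supported in $|\xi|\ge K$, the last term can be omitted.
\end{lem}

\begin{proof}
Write \eqref{lin} as $iv_t=\mathcal Lv+G$, where $\mathcal L=-M\Delta+J\partial_jh^{jk}\partial_kJ$. The real-linear operator $\mathcal L$ is symmetric for $(\cdot,\cdot)$. Put $n(t)=\|v\|_++\|\nabla v\|_+$. We use Lemma \ref{lem:mult}(1) without further mention.

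\emph{Energy.} Let $\mathcal K=\Lam^{-1}(1+\mathcal L)+(1+\mathcal L)\Lam^{-1}$ and $E=\frac12(\mathcal Kv,v)$. The contribution of $h$ to $E$ is $-(h^{jk}\partial_kJv,\Lam^{-1}\partial_jJv)$. It is $O(\delta_0\|v\|_{H^{1/2}}^2)$, because Lipschitz functions are multipliers of $H^{1/2}$. So $E\sim\|v\|_{H^{1/2}}^2$ for small $\delta_0$. We have
$$
E'=\tfrac12(\mathcal K_tv,v)-(\mathcal Kv,i\mathcal Lv)-(\mathcal Kv,iG).
$$
The first term equals $-(h^{jk}_t\partial_kJv,\Lam^{-1}\partial_jJv)=O(\delta_0n^2)$. Since $\|\mathcal Kv\|_+\lesssim n$, the third term is $O(n\|G\|_-)$. For the second term write
$$
\mathcal K=2\Lam^{-1}\mathcal L+2\Lam^{-1}+[\mathcal L,\Lam^{-1}].
$$
Complex self-adjointness gives $(\Lam^{-1}\mathcal Lv,i\mathcal Lv)=0$ and $(\Lam^{-1}v,iM\Delta v)=0$. After one integration by parts, the rest of $(\Lam^{-1}v,i\mathcal Lv)$ is $O(\delta_0n^2)$. Next,
$$
[\mathcal L,\Lam^{-1}]=J\partial_j[h^{jk},\Lam^{-1}]\partial_kJ,\qquad \mathcal Lv=\partial_ly^l\ \text{ with }\ \|y^l\|_+\lesssim n.
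$$
For any function $g$,
\begin{align*}
\partial_l\partial_j[h,\Lam^{-1}]g={}&[h,\partial_l\partial_j\Lam^{-1}]g+(\partial_lh)\partial_j\Lam^{-1}g\\
&+(\partial_jh)\partial_l\Lam^{-1}g+(\partial_l\partial_jh)\Lam^{-1}g.
\end{align*}
By \eqref{hyp} and Lemma \ref{lem:mult}(2) with $\tau=1$, this has $L^2_-$ norm $O(\delta_0\|g\|_+)$. Integrating $\partial_l$ by parts, we get $([\mathcal L,\Lam^{-1}]v,i\mathcal Lv)=O(\delta_0n^2)$. Altogether,
\begin{equation}\label{en}
|E'|\lesssim\delta_0n^2+n\|G\|_-.
\end{equation}

\emph{Morawetz identity.} Let $\Gamma(r)=\int_0^rW$ and $A(x)=\Gamma(r)\omega$, where $\omega=x/r$. Since $W$ is even, $A$ is smooth. By \eqref{W}, $A$ and its derivatives are bounded, and $\Gamma/r\gtrsim\langle r\rangle^{-1}\gtrsim W$. Therefore, as quadratic forms,
$$
\partial_jA_k=W\omega_j\omega_k+\frac\Gamma r(\delta_{jk}-\omega_j\omega_k)\gtrsim W\delta_{jk}.
$$
Also $\operatorname{div}A=W+(d-1)\Gamma/r$, so $|\Delta\operatorname{div}A|\lesssim W+\langle r\rangle^{-3}\lesssim W$.

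Put $\mathcal A=A\cdot\nabla+\frac12\operatorname{div}A$ and $I=\frac12(iv,\mathcal Av)$. Then $|I|\lesssim\|v\|_{H^{1/2}}^2$ and $I'=(\mathcal Lv+G,\mathcal Av)$. Clearly $|(G,\mathcal Av)|\lesssim n\|G\|_-$. Integration by parts gives
\begin{align*}
(-M\Delta v,\mathcal Av)&=(\partial_jA_k\,M\partial_jv,\partial_kv)-\tfrac14((\Delta\operatorname{div}A)Mv,v)\\
&\ge c\|\nabla v\|_+^2-C\|v\|_+^2.
\end{align*}
The remaining term is $-(h^{jk}\partial_kJv,\partial_jJ\mathcal Av)$. Here
$$
\partial_jJ\mathcal Av=A\cdot\nabla\partial_jJv+e_j,\qquad e_j=[\partial_jJ,A_l]\partial_lv+\tfrac12\partial_jJ(v\operatorname{div}A).
$$
Lemma \ref{lem:mult}(2) with $\tau=0$ gives $\|e_j\|_+\lesssim n$, uniformly in $\kappa$. By the two symmetries of $h^{jk}$,
$$
(h^{jk}\partial_kJv,A\cdot\nabla\partial_jJv)=-\tfrac12(\partial_l(A_lh^{jk})\partial_kJv,\partial_jJv).
$$
So the remaining term is $O(\delta_0n^2)$, and
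\begin{equation}\label{mor}
\|\nabla v\|_+^2\le CI'+C\big(\|v\|_+^2+\delta_0n^2+n\|G\|_-\big)
\end{equation}
for suitable positive constants.

Integrate \eqref{mor} in time, and bound the boundary values of $I$ by means of \eqref{en}. For small $\delta_0$, Young's inequality gives \eqref{smooth}. The last assertion follows from \eqref{poin} if $K$ is large.
\end{proof}

From now on $K$ is fixed, and $\Pi=J_K$. Apply Lemma \ref{lem:lin} with $h=0$ and $G=0$, and use \eqref{poin} and density. Adding squares over the time intervals of an atom, we obtain
\begin{equation}\label{atom}
\|\Lam^{-1}(1-\Pi)\psi\|_{L^2_tL^2_+}+\|\nabla\Lam^{-1}(1-\Pi)\psi\|_{L^2_tL^2_+}\lesssim1
\end{equation}
for every $2$-atom $\psi$ and every weight.

\subsection{Proof of Proposition \ref{prop:uniq}}
The map $u(t)\mapsto\bar u(-t)$ replaces $F(\mathbf z)$ by $\overline{F(\bar{\mathbf z})}$, which satisfies the same assumptions. So it suffices to prove the following: if two solutions $u,u'$ agree at $t=0$ and have norm at most $\ve_1$ there, then they agree on $[0,T]$ for some $T>0$.

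Choose $T\le1$ so that both have norm at most $2\ve_1$ on $[0,T]$. For $|\beta|\le4+\sigma$, the functions $Z^\beta F(\mathbf u)$ and $Z^\beta F(\mathbf u')$ are $O(\ve_1)$ in $L^\infty_tH^d$. By Duhamel's formula, $\Lam^dZ^\beta u$ and $\Lam^dZ^\beta u'$ are $O(\ve_1)$ in $V$. Corollary \ref{cor:W} and Lemma \ref{lem:sob} give a weight with $|u|_4+|u'|_4\lesssim\ve_1W$.

The difference $v=u-u'$ solves \eqref{lin} with $J$ the identity, with coefficients
$$
\int_0^1h^{jk}(s\mathbf u+(1-s)\mathbf u')\,ds,
$$
and with $|G|\lesssim\ve_1W(|v|+|\nabla v|)$. The equation expresses $\mathbf u_t$ and $\mathbf u'_t$ through spatial derivatives of order at most $4$. So \eqref{hyp} holds for small $\ve_1$, and \eqref{smooth} gives
$$
\|v\|_{L^\infty_tH^{1/2}}+\|\nabla v\|_{L^2_tL^2_+}\lesssim\ve_1\|\nabla v\|_{L^2_tL^2_+}+T^{1/2}\|v\|_{L^\infty_tL^2}.
$$
Hence $v=0$ if $\ve_1$ and $T$ are small. \qed

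\section{Small data scattering}

By time reversal it suffices to consider $t\ge0$. Fix $\kappa\ge1$ and put $J=J_\kappa$. We first solve the regularized problem
\begin{equation}\label{reg}
iu_t+M\Delta u=JF(\mathbf f),\qquad f=Ju,\qquad u(0)=J\varphi.
\end{equation}
Consider the closed subspace of $\HN$ formed by the functions with Fourier support in $|\xi|\le2\kappa$. On it $\Delta$ is bounded. The right side of \eqref{reg} is Lipschitz on a ball about the origin whose radius does not depend on $\kappa$. So \eqref{reg} has a $C^1$ solution for as long as it stays in this ball. Set
$$
v_\alpha=Z^\alpha u,\qquad v^{\rm hi}_\alpha=(1-\Pi)v_\alpha,\qquad h^{jk}=h^{jk}(\mathbf f),
$$
and define
\begin{gather}
G_\alpha=Z^\alpha F(\mathbf f)-\partial_j(h^{jk}\partial_kJv^{\rm hi}_\alpha),\label{G}\\
X(T)=\sum_{|\alpha|\le N}\big(\|v_\alpha\|_{L^\infty_tH^{1/2}}+\|\Lam^{-1}v_\alpha\|_V\big).\notag
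\end{gather}
All space-time norms are taken over $[0,T)$.

\begin{prop}\label{prop:ap}
Suppose that $\delta=X(T)$ is sufficiently small. Then there is a weight $W$ such that, for $|\alpha|\le N$,
\begin{gather}
|f|_4\lesssim\delta W,\qquad\|\nabla v^{\rm hi}_\alpha\|_{L^2_tL^2_+}\lesssim\ve+\delta^2,\qquad\|G_\alpha\|_{L^2_tL^2_-}\lesssim\delta(\ve+\delta),\label{ap1}\\
\|\Lam^{-1}(v_\alpha-S(t)v_\alpha(0))\|_V\lesssim\delta(\ve+\delta).\label{ap2}
\end{gather}
Moreover, $\delta\lesssim\ve+\delta^2$. All constants are independent of $T$ and $\kappa$.
\end{prop}

We prove this in the next three subsections.

\subsection{The nonlinear terms and the weight}
Write $F=F_2+F_3$, where $F_2$ is the quadratic Taylor polynomial, so that $F_3=O(|\mathbf z|^3)$. Let $h_3^{jk}$ be the part of $h^{jk}$ that comes from $F_3$. By Leibniz' rule, $Z^\alpha F_2(\mathbf f)$ is a finite sum of terms
\begin{equation}\label{quad}
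B(\partial^{\gamma_1}Z^{\beta_1}f,\partial^{\gamma_2}Z^{\beta_2}f),\qquad|\beta_1|\le\tfrac N2,\quad|\beta_2|\le N,\quad|\gamma_1|,|\gamma_2|\le2,
\end{equation}
where $B$ is a constant real-bilinear map. If $d=3$, then (F3) gives $|\gamma_1|+|\gamma_2|\ge1$.

Now expand $Z^\alpha F(\mathbf f)$ by the chain rule. In each term, all factors but one involve at most $N_0$ vector fields. Such factors are $O(\delta)$ in $W^{2,\infty}$, by Sobolev's inequality and \eqref{count}. The remaining factor is $\partial^\gamma Z^\beta f$ with $|\gamma|\le2$ and $|\beta|\le N$. In particular,
\begin{equation}\label{H-2}
\|Z^\alpha F(\mathbf f)\|_{H^{-2}}\lesssim\delta^2.
\end{equation}
The case $|\gamma|=2$, $|\beta|=N$ occurs only in the term $h^{jk}\partial_j\partial_kZ^\alpha f$. In every other case the factor is bounded by $|\nabla f|_N$ if $\gamma\ne0$, and by $|f|_N$ if $\gamma=0$. Therefore
\begin{equation}\label{R}
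\begin{aligned}
Z^\alpha F(\mathbf f)&=\partial_j(h^{jk}\partial_kJv_\alpha)+R_\alpha,\\
|R_\alpha|&\lesssim|f|_{N_0}|\nabla f|_N+\big(|\nabla f|_{N_0-1}+|f|_{N_0}^2\big)|f|_N
\end{aligned}
\end{equation}
when $d=3$. When $d\ge4$ the same holds with $|f|_{N_0}$ in place of $|\nabla f|_{N_0-1}$. Similarly, in every dimension,
\begin{equation}\label{R3}
\begin{aligned}
Z^\alpha F_3(\mathbf f)&=\partial_j(h_3^{jk}\partial_kJv_\alpha)+R_{\alpha,3},\\
|h_3|&\lesssim|f|_{N_0}^2,\qquad|R_{\alpha,3}|\lesssim|f|_{N_0}^2(|f|_N+|\nabla f|_N).
\end{aligned}
\end{equation}

Let $\mathcal W$ consist of the functions
$$
Jv_\beta\quad(|\beta|\le N_0+\sigma),\qquad\partial^\gamma J\Pi v_\beta\quad(|\beta|\le N,\ |\gamma|\le1).
$$
By \eqref{count}, each $w\in\mathcal W$ satisfies $\|\Lam^dw\|_V\lesssim\delta$. Put $U=\sum_{w\in\mathcal W}\av w$. Put $U_1=\sum_{w\in\mathcal W}\av{\nabla w}$ if $d=3$, and $U_1=U+\sum_{w\in\mathcal W}\av{\nabla w}$ if $d\ge4$. Lemma \ref{lem:V} and Corollary \ref{cor:W} give a weight $W$ such that
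\begin{equation}\label{U}
U\lesssim\delta W,\qquad\|U\|_{L^p_{t,x}}\lesssim\delta\quad(\tilde q\le p\le\infty),\qquad\|U_1\|_{L^q_{t,x}}\lesssim\delta.
\end{equation}
By Lemma \ref{lem:sob},
\begin{equation}\label{pt}
|f|_{N_0}\lesssim U,\qquad|\nabla f|_{N_0-1}\lesssim\min(U,U_1).
\end{equation}
This contains the first bound in \eqref{ap1}.

Next we check \eqref{hyp}. The bounds for $h$, $\nabla h$ and $\nabla^2h$ follow from $|f|_4\lesssim\delta W$. For $h_t$ we use $f_t=iM\Delta f-iJ^2F(\mathbf f)$. By the last property in \eqref{W}, the operator $J$ preserves pointwise bounds by $W$ up to a constant. Hence $|\mathbf f_t|\lesssim\delta W$, and \eqref{hyp} holds for small $\delta$.

\subsection{High frequencies}
Put
$$
Y=\sum_{|\beta|\le N}\|\nabla v^{\rm hi}_\beta\|_{L^2_tL^2_+},\qquad H=\sum_{|\beta|\le N}\big(\av{Jv^{\rm hi}_\beta}+\av{\nabla Jv^{\rm hi}_\beta}\big).
$$
The quantity $Y$ is finite, and $\|H\|_{L^2_tL^2_+}\lesssim Y$ by \eqref{poin}. Splitting $v_\beta=v^{\rm hi}_\beta+\Pi v_\beta$, we find
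\begin{equation}\label{top}
\av{\,|f|_N}\lesssim H+U,\qquad\av{\,|\nabla f|_N}\lesssim H+\min(U,U_1).
\end{equation}
Since $G_\alpha=R_\alpha+\partial_j(h^{jk}\partial_kJ\Pi v_\alpha)$, the bounds \eqref{R}, \eqref{pt} and \eqref{top} give
$$
\av{G_\alpha}\lesssim U(H+U_1+U^2).
$$
Using $U^2/W\lesssim\min(\delta^2W,\delta U)$ and \eqref{U}, we obtain
\begin{equation}\label{Gest}
\begin{aligned}
\|G_\alpha\|_{L^2_tL^2_-}^2&\lesssim\delta^2\iint WH^2+\delta\iint(UU_1^2+U^5)\\
&\lesssim\delta^2Y^2+\delta\|U\|_{L^{\tilde q}}\|U_1\|_{L^q}^2+\delta^6\lesssim\delta^2Y^2+\delta^4.
\end{aligned}
\end{equation}

The function $v^{\rm hi}_\alpha$ solves \eqref{lin} with forcing term
\begin{equation}\label{force}
J(1-\Pi)G_\alpha-J\Pi\partial_j(h^{jk}\partial_kJv^{\rm hi}_\alpha).
\end{equation}
The multiplier $\Pi\partial_j$ is bounded on $L^2_-$, and $|h|\lesssim\delta W$. So the norm of \eqref{force} in $L^2_tL^2_-$ is $O(\delta Y+\delta^2)$. Apply Lemma \ref{lem:lin}, sum over $\alpha$, and absorb the term $\delta Y$. This gives
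\begin{equation}\label{hi}
Y+\sum_{|\alpha|\le N}\|v^{\rm hi}_\alpha\|_{L^\infty_tH^{1/2}}\lesssim\ve+\delta^2.
\end{equation}
Together with \eqref{Gest}, this proves \eqref{ap1}.

\subsection{The estimate in $V$}
By \eqref{dual}, the bound \eqref{ap2} follows from \eqref{hi} and
\begin{equation}\label{goal}
\Big|\int_0^T(Z^\alpha F(\mathbf f),J\Lam^{-1}\psi)\,dt\Big|\lesssim\delta Y+\delta^2\quad\text{for all 2-atoms }\psi.
\end{equation}
For the contribution of $(1-\Pi)\psi$, insert \eqref{G} and integrate $\partial_j$ by parts. The required bound then follows from \eqref{atom} and \eqref{Gest}.

It remains to test against $\phi=J\Lam^{-1}\Pi\psi$. This function has Fourier support in $|\xi|\le2K$, and $\|\Lam^s\phi\|_V\lesssim_s1$ for every $s$.

\emph{Cubic and higher terms.} Let $\Phi=\av\phi+\av{\nabla\phi}$. By \eqref{V2}, $\|\Phi\|_{L^p_{t,x}}\lesssim1$ for $p\ge\tilde q$. From \eqref{R3}, \eqref{pt}, \eqref{top} and \eqref{U},
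\begin{align*}
\Big|\int_0^T(Z^\alpha F_3(\mathbf f),\phi)\,dt\Big|&\lesssim\iint U^2(H+U)\Phi\\
&\lesssim Y\delta^{1/2}\|U\|_{L^5}^{3/2}\|\Phi\|_{L^5}+\|U\|_{L^4}^3\|\Phi\|_{L^4}\lesssim\delta^2Y+\delta^3.
\end{align*}

\emph{Quadratic terms.} Consider a term \eqref{quad}, and write $f_1=Z^{\beta_1}f$ and $f_2=Z^{\beta_2}f$. By \eqref{count},
\begin{equation}\label{f12}
\sum_{|\beta|\le\sigma}\|\Lam^{d+2}\Omega^\beta f_1\|_V+\|\Lam^{-1}f_2\|_V\lesssim\delta.
\end{equation}
We must sum
$$
\mathcal I_{\lambda\mu\nu}=\Big|\int_0^T\big(B(\partial^{\gamma_1}P_\lambda f_1,\partial^{\gamma_2}P_\mu f_2),P_\nu\phi\big)\,dt\Big|
$$
over dyadic $\lambda,\mu$ and $\nu\lesssim K$. Let $L$ be the largest of the three frequencies and $l$ the smallest. The integral vanishes unless the middle frequency is comparable to $L$. If $L\gg K$, this means $\lambda\sim\mu\sim L$.

On each sphere, estimate the first factor in $L^\infty$ by Lemma \ref{lem:sob}, and the other two in $L^2$. In $(t,\rho)$, place the factor with frequency $l$ in $L^{\tilde q}$ and the other two in $L^q$. Then apply \eqref{V1} and \eqref{f12}.

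If $d=3$, then $1\le|\gamma_1|+|\gamma_2|\le4$, so the derivatives contribute at most $L+L^4$. Hence
$$
\mathcal I_{\lambda\mu\nu}\lesssim\delta^2\,l^{\frac1{34}}L^{-\frac9{17}}(L+L^4)\langle L\rangle^{-4}.
$$
This is summable over dyadic $l\le L$, since summation in $l$ leaves $\delta^2L^{-1/2}(L+L^4)\langle L\rangle^{-4}$. The convergence as $L\to0$ uses (F3).

If $d\ge4$, all frequencies are at least $1$, and $l\lesssim K$. Hence
$$
\mathcal I_{\lambda\mu\nu}\lesssim\delta^2L^{\frac{d-4}3}L^4L^{-d-1}=\delta^2L^{-\frac{2d-5}3},
$$
which is again summable.

This proves \eqref{goal}, and with it \eqref{ap2}. Finally, $\|\Pi v_\alpha\|_{L^\infty_tH^{1/2}}\lesssim\|\Lam^{-1}v_\alpha\|_V$. So \eqref{ap2} and \eqref{hi} give $\delta\lesssim\ve+\delta^2$. Proposition \ref{prop:ap} is proved. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Denote the solution of \eqref{reg} by $u_\kappa$. Since $S(-t)u_\kappa$ is $C^1$ in time, $X(T)$ is continuous in $T$, and $X(0+)\lesssim\ve$. For small $\ve$, Proposition \ref{prop:ap} and a continuity argument show that $u_\kappa$ is global and that $X(T)\lesssim\ve$ for all $T$. Let $W_\kappa$ be the weight given by Proposition \ref{prop:ap} for $T=\kappa$.

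\emph{Existence.} The functions $Z^\alpha u_\kappa$, $|\alpha|\le N$, are bounded in $L^\infty_tH^{1/2}$. By \eqref{H-2} they are uniformly Lipschitz in $H^{-2}$. By the Arzel\`a--Ascoli theorem, along a sequence $\kappa\to\infty$ they converge to $Z^\alpha u$ for some function $u$. The convergence is weak in $H^{1/2}$ at every time, and strong in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$. In particular, $J_\kappa u_\kappa$ converges locally uniformly with four spatial derivatives, and $u$ satisfies \eqref{eq}.

From now on $v_\alpha$, $v^{\rm hi}_\alpha$, $h$ and $G_\alpha$ refer to $u$, with $J$ the identity. Each $v_\alpha$ is Lipschitz in $H^{-2}$. By weak lower semicontinuity, on $[0,\infty)$ we have
\begin{equation}\label{lim1}
\|v_\alpha\|_{L^\infty_tH^{1/2}}\lesssim\ve,\qquad\|\Lam^{-1}(v_\alpha-S(t)Z^\alpha\varphi)\|_V\lesssim\ve^2.
\end{equation}
Passing to a further subsequence, we may assume that each coefficient $c_k$ of $W_\kappa$ converges. Then $W_\kappa$ converges locally uniformly to a weight $W$. The expressions \eqref{G} converge as distributions. So \eqref{ap1} passes to the limit:
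\begin{equation}\label{lim2}
|u|_4\lesssim\ve W,\qquad\nabla v^{\rm hi}_\alpha\in L^2_tL^2_+,\qquad G_\alpha\in L^2_tL^2_-.
\end{equation}
In particular, \eqref{hyp} holds for $h$.

\emph{Continuity in the top norm.} By \eqref{force} and \eqref{lim2}, $y=v^{\rm hi}_\alpha$ solves \eqref{lin} with $J$ the identity and with some $G\in L^2_tL^2_-$. For $\lambda\ge1$, the function $J_\lambda y$ solves the same equation with forcing term
$$
G^\lambda=J_\lambda G+\partial_j[J_\lambda,h^{jk}]\partial_ky.
$$
By Lemma \ref{lem:mult}, the operators $\partial_j[J_\lambda,h]=[\partial_jJ_\lambda,h]-(\partial_jh)J_\lambda$ are uniformly bounded from $L^2_tL^2_+$ to $L^2_tL^2_-$. They tend to zero on every $g\in C_0^\infty$, since
$$
\partial_j[J_\lambda,h]g=(J_\lambda-1)\partial_j(hg)-\partial_j(h(J_\lambda-1)g).
$$
By density they tend to zero strongly. Hence $G^\lambda\to G$ in $L^2_tL^2_-$.

Now apply Lemma \ref{lem:lin} to $(J_\lambda-J_\mu)y$. Its Fourier support lies in $|\xi|\ge K$, and the constant does not depend on $T$. It follows that $J_\lambda y$ is a Cauchy sequence in $L^\infty([0,\infty);H^{1/2})$. Therefore
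\begin{equation}\label{tight}
\lim_{\lambda\to\infty}\sup_{t\ge0}\|(1-J_\lambda)v_\alpha(t)\|_{H^{1/2}}=0,\qquad|\alpha|\le N.
\end{equation}
Each $J_\lambda v_\alpha$ is continuous in $H^{1/2}$, so $u\in C([0,\infty);\HN)$. Uniqueness follows from Proposition \ref{prop:uniq}.

\emph{Scattering.} By \eqref{lim1}, $S(-t)v_\alpha(t)$ has finite $2$-variation in $H^{-1}$. It therefore converges in $H^{-1}$ as $t\to\infty$. By \eqref{tight}, it converges in $H^{1/2}$ as well. Since $S(t)$ commutes with $Z$, the function $S(-t)u(t)$ converges in $\HN$ to some $\varphi_+$. The second bound in \eqref{lim1} for $|\alpha|\le1$ gives $\|\varphi_+-\varphi\|_{L^2}\lesssim\ve^2$. \qed

\section{Non-existence of scattering}

We prove Theorem \ref{thm:non} by a test function argument. For an analogous statement about $|u|^2$ in two dimensions, see Shimomura and Tsutsumi \cite{ST}. Let
$$
\zeta_R(t,x)=\chi(t/R^2)^4\chi(x/R)^4,\qquad R\ge1,
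$$
where $\chi$ also denotes the corresponding cutoff on the line. If $m=1$ and $M=1$, then in any dimension
\begin{equation}\label{test}
\int_0^\infty\!\!\int F\zeta_R\,dx\,dt=-i\int\varphi\,\zeta_R(0)\,dx+\int_0^\infty\!\!\int u\,(-i\partial_t+\Delta)\zeta_R\,dx\,dt.
\end{equation}

Let $u$ be as in Theorem \ref{thm:non}. Since $u$ scatters, the set $\{e^{-it\Delta}u(t):t\ge0\}$ is precompact in $L^2$. Hence
$$
\sup_{t\ge0}\|\widehat u(t)\|_{L^2(|\xi|\le R^{-1/2})}\to0\quad\text{as }R\to\infty.
$$
The functions $R^{-1}\zeta_R(0)$ and $R(-i\partial_t+\Delta)\zeta_R(t)$ have the form $R^{-1}g(x/R)$, with $g$ in a bounded subset of the Schwartz class. So they are bounded in $L^2(\R^2)$, and their Fourier transforms tend to zero in $L^2(|\xi|\ge R^{-1/2})$, uniformly in $t$. The time integration in \eqref{test} runs over $[0,2R^2]$. By Plancherel's theorem, both terms on the right of \eqref{test} are $o(R)$. Therefore
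\begin{equation}\label{small}
\int_0^{R^2}\!\!\int_{|x|\le R}|\nabla u|^2\,dx\,dt=o(R).
\end{equation}

Suppose that $\varphi_+\ne0$. By the standard asymptotics of the free flow,
$$
\lim_{t\to\infty}\int_{|x|\le bt}|\nabla e^{it\Delta}\varphi_+|^2dx=(2\pi)^{-2}\int_{|\xi|\le b/2}|\xi|^2|\widehat\varphi_+|^2d\xi,
$$
and this is positive for some $b\ge1$. Convergence in $H^1$ then gives $c,t_0>0$ such that $\int_{|x|\le bt}|\nabla u(t)|^2dx\ge c$ for $t\ge t_0$. Integrating over $t_0\le t\le R/b$, we see that the left side of \eqref{small} is at least $c(R/b-t_0)$. This contradicts \eqref{small}, so $\varphi_+=0$.

Finally, let $\varphi$ be a small nonzero multiple of a fixed nonzero $C_0^\infty$ function. Then $\|\varphi\|_{L^2}\sim\ve$, and the second bound in \eqref{scat} would force $\varphi_+\ne0$. This completes the proof. \qed

\begin{rem}\label{rem:3d}
For completeness we recall the argument of Ikeda and Inui \cite{II}, which shows that (F3) cannot be dropped. Let $d=3$, $F=|u|^2$ and $\varphi=-i\ve\langle x\rangle^{-7/4}$. This function is radial and belongs to every $H^s$. Suppose that there is a global solution, and put $I_R=\iint|u|^2\zeta_R$. Since $|(-i\partial_t+\Delta)\zeta_R|\lesssim R^{-2}\zeta_R^{1/2}$, the identity \eqref{test} gives
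$$
I_R+c\ve R^{5/4}\le CR^{1/2}I_R^{1/2}\le I_R+C'R.
$$
For any $\ve>0$ this is impossible when $R$ is large.
\end{rem}

\end{document}
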